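\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ep}{\epsilon}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
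\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Roots of unity, dimension and mod $p^2$ liftings]{Roots of unity, dimension and mod $p^2$ liftings over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when $n$-dimensional mod $p$ Galois representations of a global field $L$ lift mod $p^2$. We show that (i) for $n\ge 8$ and $p$ large in terms of $n$, they all lift if and only if $\mu_{p^2}\subset L(\mu_p)$; (ii) representations over $\F_p$ of dimension at most four always lift; and (iii) this fails in dimension five, already over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

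Let $G_L$ be the absolute Galois group of a field $L$, and let $k$ be a finite field of characteristic $p$. We say that a continuous representation $\rho:G_L\to\GL_n(k)$ \emph{lifts} if it is the reduction of a continuous representation $G_L\to\GL_n(W_2(k))$. If $L$ has characteristic $p$, then $G_L$ has $p$-cohomological dimension at most one and every $\rho$ lifts. We therefore assume throughout that the characteristic of $L$ is not $p$.

By Kummer theory every $\rho$ lifts when $n\le 2$ (Khare and Serre, see \cite{Kh}). Merkurjev and Scavia \cite{MS1,MS2} showed that over general fields this fails for $n=3$ and every odd $p$. Over a local field every $\rho$ lifts, by a theorem of B\"ockle \cite{Bo}, who also treated certain representations of global fields with large image; see \cite{CDF} for work on flags over local fields.

For global fields, odd $p$ and arbitrary image, the positive result known beyond dimension two is due to Khare and Larsen \cite[Theorem 5.4]{KL}. They proved that if $L$ is a number field, or a non-archimedean local field of characteristic zero, and $\mu_{p^2}\subset L$, then every $\rho:G_L\to\GL_3(\F_p)$ lifts, and a unitriangular $\rho$ has a unitriangular lift.

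Scavia \cite{Sc} recently proved that over a global field every $\rho$ lifts if $p=2$. For $p$ odd and $\mu_{p^2}\not\subset L(\mu_p)$ he constructed a representation of dimension $2p[L(\mu_p):L]$ which does not lift. Over $\Q$ its dimension is $2p(p-1)$. (If ramified coefficient rings are allowed, lifts to characteristic zero always exist, by Luo \cite{Lu}.)

\subsection{Questions}
These results suggest two questions about the hypotheses in the theorem of Khare and Larsen.

\begin{quest}\label{q1}
Does the theorem hold in dimensions greater than three?
\end{quest}

\begin{quest}\label{q2}
Up to what dimension can one dispense with the roots of unity? Does this dimension grow with $p$?
\end{quest}

The case $n=3$ of Question \ref{q2}, together with the case $k\neq\F_p$, is left open in \cite[Remark 5.5]{KL}.

\subsection{Structure of the paper}
In \S\ref{obstruction} we use duality to express the obstruction to lifting through sums of local invariants. In \S\ref{all} we answer Question \ref{q1} in every dimension, apart from finitely many primes. Write $U_n\subset\GL_n$ for the group of upper unitriangular matrices.

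\begin{thmalph}[see \S\ref{all}]\label{A}
For every $n$ there is a number $p_0(n)$ with the following property. Let $k$ be a finite field of characteristic $p>p_0(n)$, and let $L$ be a global field or a non-archimedean local field with $\mu_{p^2}\subset L(\mu_p)$. Then:
\begin{enumerate}
\item every representation $G_L\to U_n(k)$ lifts to $U_n(W_2(k))$;
\item every representation $G_L\to\GL_n(k)$ lifts to $\GL_n(W_2(k))$.
\end{enumerate}
\end{thmalph}

The bound depends on neither $L$ nor $k$. One can take $p_0(3)=2$ (Remark \ref{three}), so the theorem contains that of \cite{KL}. The idea is that a class which could obstruct the local-global principle defines a central extension of a nilpotent Lie algebra, and becomes trivial when we pass to this extension.

Sections \ref{four} and \ref{examples} concern Question \ref{q2}.

\begin{thmalph}[see \S\ref{four}]\label{B}
Let $L$ be any global field, $k$ a finite field of odd characteristic $p$, and $n\le4$. If $(n,p)=(4,3)$, assume that $k=\F_3$. Then every representation $G_L\to\GL_n(k)$ lifts.
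\end{thmalph}

\begin{thmalph}[see \S\ref{examples}]\label{C}
Let $p\ge5$, and let $L$ be any global field with $\mu_{p^2}\not\subset L(\mu_p)$, for instance $L=\Q$. For every $n\ge\min(p,8)$ there is a representation $G_L\to\GL_n(\F_p)$ which does not lift.
\end{thmalph}

Thus the dimension $2p[L(\mu_p):L]$ of \cite{Sc} can be replaced by an absolute constant. Theorems \ref{A} and \ref{C} together show that the hypothesis of Theorem \ref{A} is the exact one.

\begin{cor}
Let $n\ge8$, let $k$ be a finite field of characteristic $p>\max(3,p_0(n))$, and let $L$ be a global field. Every representation $G_L\to\GL_n(k)$ lifts if and only if $\mu_{p^2}\subset L(\mu_p)$.
\end{cor}

Theorem \ref{B}, Theorem \ref{C} for $p=5$, and \cite[Theorem 1.2]{Sc} for $p=2$ determine the dimensions in which no hypothesis at all is needed.

\begin{cor}
The assertion that every representation $G_L\to\GL_n(\F_p)$ lifts to $\GL_n(\Z/p^2\Z)$, for all global fields $L$ and all primes $p$, is true if and only if $n\le4$.
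\end{cor}

Two of our arguments have close relatives in \cite{Sc}. Scavia's proof for $p=2$ also raises the obstruction class to an extension of the adjoint module by a trivial module, which he does by means of a quadratic form. His examples, like ours, are detected by Brauer reciprocity applied to a locally split self-extension whose local traces vary with the place. His come from $2p$-dimensional modules for $\Z/p\Z\times\Z/p\Z$, while ours come from non-abelian $p$-groups normalized by a torus. The cases that we do not settle are listed in Remark \ref{open}.

\section{Obstruction classes over local and global fields}\label{obstruction}

From now on $p$ is odd, $W=W_2(k)$, and homomorphisms and cochains are continuous. We identify $k$ with $pW$ through multiplication by $p$. For a $k$-vector space $M$ we put $M^*=\Hom_k(M,k)$. Let $\gl\supset\fb\supset\fu$ be the spaces of all, of upper triangular, and of strictly upper triangular $n\times n$ matrices over $k$. More generally, $\fp\supset\fb$ will be an algebra of block upper triangular matrices, and $\fn$ its ideal of matrices with zero diagonal blocks. The trace form identifies $\gl^*$ with $\gl$, and $\fn^\perp$ with $\fp$.

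\subsection{General fields}
Given a surjection of finite groups $\tilde E\to E$ with abelian kernel $M$, the obstruction to lifting a homomorphism $r:\Gamma\to E$ is the class in $H^2(\Gamma,M)$ of $s(\sigma)s(\tau)s(\sigma\tau)^{-1}$, where $s$ is a set-theoretic lift of $r$. So $\rho:G_L\to\GL_n(k)$ has an obstruction $\alpha\in H^2(L,\gl)$. If $\rho$ takes values in $1+\fn$, then $\alpha$ is the image of the obstruction $\alpha_\fn\in H^2(L,\fn)$ to finding a lift of the same shape.

The vanishing of $\alpha$ is unaffected by enlarging $k$, and is inherited by direct summands of $\rho$. Restriction to an extension of $L$ of degree prime to $p$ is injective on these cohomology groups. So in proving that $\alpha$ or $\alpha_\fu$ vanishes we may assume, as in \cite{KL}, that $\mu_p\subset L$ and, passing to a Sylow subgroup of the image, that $\rho$ takes values in $U_n(k)$.

Let $\beta:H^1(\Gamma,k)\to H^2(\Gamma,k)$ be the obstruction to lifting a homomorphism $\Gamma\to k$ to $W$. Write the mod $p^2$ cyclotomic character of $G_L$ as $[\chi](1+p\omega)$, where $[\chi]$ is the Teichm\"uller lift of the mod $p$ cyclotomic character $\chi$ and $\omega\in H^1(L,\F_p)$. If $\mu_p\subset L$, then by Kummer theory every $y\in H^1(L,k)$ lifts to a cocycle with values in $W\otimes\mu_{p^2}$. The cocycle relation gives
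\begin{equation}\label{kummer}
\beta(y)=-\omega\cup y.
\end{equation}
In particular $\beta=0$ if $\mu_{p^2}\subset L$.

\subsection{Global fields}
Let $L$ be a global field containing $\mu_p$, and fix an isomorphism $\mu_p\cong\F_p$. For each finite place $v$ we have a decomposition group $G_v$ and an isomorphism $\inv_v:H^2(L_v,k)\to k$. Let $M$ be a finite $k[G_L]$-module.

\begin{defn}
A \emph{test pair} $(\xi,m)$ for $M$ consists of a cocycle $\xi\in Z^1(G_L,M^*)$ and elements $m_v\in M^*$, one for each finite place, such that $\xi(\sigma)=\sigma m_v-m_v$ for $\sigma\in G_v$.
\end{defn}

Let $\alpha\in H^2(L,M)$ be the class of a cocycle $a$. Since $H^3(L,k)=0$, we can write $a\cup\xi=dc$. Put
\[
\langle\alpha;\xi,m\rangle=\sum_v\inv_v(a\cup m_v-c).
\]
For almost all $v$ the cocycle $a\cup m_v-c$ is inflated from the unramified quotient of $G_v$, so the sum is finite. It is independent of $c$ by the reciprocity law for the Brauer group. It is independent of $a$, since replacing $(a,c)$ by $(a+db,c+b\cup\xi)$ changes the local cocycle by $d(b\cup m_v)$. It is additive in $\alpha$ and in $(\xi,m)$.

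\begin{lem}\label{test}
\begin{enumerate}
\item If $\phi:M'\to M$ is equivariant and $\alpha=\phi_*\alpha'$, then $\langle\alpha;\xi,m\rangle=\langle\alpha';\phi^*\xi,\phi^*m\rangle$.
\item If $\xi=dm_0$ with $m_0\in M^*$, then
\[\langle\alpha;\xi,m\rangle=\sum_v\inv_v(\alpha\cup(m_v-m_0)).\]
\item We have $\alpha=0$ if and only if $\langle\alpha;\xi,m\rangle=0$ for all test pairs.
\item We have $\xi(\sigma)\in(\sigma-1)M^*$ for every $\sigma\in G_L$. In particular $\xi$ factors through any quotient of $G_L$ through which the action on $M$ factors.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear, and for (2) we take $c=a\cup m_0$.

For (3), suppose that all the values vanish. Taking $\xi=0$ and all but one of the $m_v$ equal to $0$, we see from local duality that $\alpha$ is everywhere locally trivial. By the Poitou--Tate theorem, the everywhere locally trivial classes in $H^2(L,M)$ and in $H^1(L,M^*)$ are in perfect duality. Up to sign and the trace from $k$ to $\F_p$, the pairing is given by the cochain formula above (see \cite[\S3]{Ta} and \cite[I, \S4]{Mi}). Hence $\alpha=0$.

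For (4), let $G_L$ act on the finite set $M^*$ by $x\mapsto\sigma x+\xi(\sigma)$. Each $G_v$ has a fixed point, so by the Chebotarev density theorem each $\sigma$ has one.
\end{proof}

By (2), replacing $(\xi,m_v)$ by $(\xi-dm_0,m_v-m_0)$ does not change $\langle\alpha;\xi,m\rangle$. By (4) we can thus \emph{normalize} $\xi$ to vanish at any one given element.

\subsection{The local terms}
For matrices, $\log$ and $\exp$ denote the usual series with the terms of degree $\ge p$ omitted. Let $\ep^2=0$. A cocycle $\xi\in Z^1(G,\gl)$ on a subgroup $G\subset U_n(k)$ is the same as a homomorphism
\[
G\to\GL_n(k[\ep]),\qquad \gamma\mapsto\gamma_\ep=(1+\ep\xi(\gamma))\gamma .
\]
Call $\xi$ \emph{pointwise trivial} if for each $\gamma\in G$ there is $m_\gamma\in\gl$ with $\xi(\gamma)=\gamma m_\gamma\gamma^{-1}-m_\gamma$, that is, $\gamma_\ep=(1-\ep m_\gamma)\gamma(1+\ep m_\gamma)$. In this case $\tr\xi=0$, and we define
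\[
f:G\to k,\qquad f(\gamma)=\tr(m_\gamma\log\gamma).
\]
This does not depend on $m_\gamma$, because the product of $\log\gamma$ with a matrix commuting with $\gamma$ is nilpotent.

\begin{lem}\label{euler}
Suppose that $G\subset1+\fn$ and that $\xi$ is pointwise trivial with values in $\fp$. If $h\in\fp$ and $[h,\log\gamma]=\log\gamma$, then $f(\gamma)=\tr(h\xi(\gamma))$.
\end{lem}

\begin{proof}
Put $Z=\log\gamma$. Then $\log\gamma_\ep=Z+\ep[Z,m_\gamma]$. Expanding the logarithm shows that $[Z,m_\gamma]\equiv\xi(\gamma)$ modulo $\fn$. Hence
\[
f(\gamma)=\tr(m_\gamma[h,Z])=\tr(h[Z,m_\gamma])=\tr(h\xi(\gamma)).\qedhere
\]
\end{proof}

Note that $\tr(h\xi(\gamma))$ depends only on $h$ modulo $\fn$, and that for fixed $h$ it is additive in $\gamma$.

\begin{lem}\label{local}
Let $\rho:\Gamma\to1+\fn$ be a homomorphism from a profinite group, and let $m\in\fn^*$ be $\Gamma$-invariant. Assume one of the following:
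\begin{enumerate}
\item[(a)] $n\in\{3,4\}$ and $\fn=\fu$, or $n=4$ and $\fn=\{x\in\fu: x_{23}=0\}$;
\item[(b)] $n\le p$ and $\rho(\Gamma)$ is cyclic.
\end{enumerate}
Then $m\circ\log\circ\rho$ is a homomorphism, and $\alpha_\fn\cup m=\beta(m\circ\log\circ\rho)$.
\end{lem}

\begin{proof}
(a) Let $\tilde\fn$ be the analogue of $\fn$ over $W$. Lift $m$ to a linear form $\tilde m$ on $\tilde\fn$ by taking the Teichm\"uller lifts of its values on the matrix units $E_{ij}$. Let $R$ and $\tilde R$ be the radicals of the alternating forms $m([x,x'])$ and $\tilde m([x,x'])$. They are closed under multiplication, and $1+R$ is the stabilizer of $m$.

We claim that $\tilde R\to R$ is onto, and that $\tilde m$ kills all products of $p$ elements of $\tilde R$. For $n=3$, and for $\fn=\{x_{23}=0\}$, the lifted form is $\tilde m(E_{1n})$ times a perfect form on $\tilde\fn/WE_{1n}$, and $\tilde\fn^3=0$. The claim follows in these cases.

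Now let $n=4$ and $\fn=\fu$. If $m(E_{14})=0$, then $\tilde m$ kills $\tilde\fn^3$ and the lifted form is
\[
(\tilde m(E_{13})x_{12}-\tilde m(E_{24})x_{34})\wedge x_{23}.
\]
This is either zero or the product of two linear forms independent mod $p$, so the claim holds. If $m(E_{14})\ne0$, the form is perfect on the span of $E_{12},E_{24},E_{13},E_{34}$. The orthogonal complement is free of rank two and has $E_{14}$ as a basis vector, so it equals $\tilde R$ and maps onto $R$. Pairing with $E_{24}$ and $E_{13}$ shows that $x_{12}=x_{34}=0$ on $\tilde R$, so $\tilde R^3=0$. This proves the claim.

Since $\tilde m$ kills commutators in $\tilde R$, the Campbell--Hausdorff formula in degrees $<p$ shows that $\tilde m\circ\log:1+\tilde R\to W$ is a homomorphism. Choose a set-theoretic lift $s:\Gamma\to1+\tilde R$ of $\rho$. Applying this homomorphism to $s(\sigma)s(\tau)s(\sigma\tau)^{-1}$ gives the formula.

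(b) Write $\rho=\gamma^y$ with $y\in H^1(\Gamma,\F_p)$, and lift $\gamma$ to $\tilde\gamma\in1+\tilde\fn$. As $(\tilde\gamma-1)^p=0$, the binomial theorem gives $\tilde\gamma^p=1+p\log\gamma$. So $\alpha_\fn=\beta(y)\log\gamma$, while $\log\rho=y\log\gamma$.
\end{proof}

\begin{prop}\label{formula}
Let $L$ be a global field containing $\mu_p$, let $\rho:G_L\to1+\fn$ have image $G$, and let $(\xi,m)$ be a test pair for $\gl$ such that $\xi$ takes values in $\fp$. Suppose that for each $v$, either $m_v=0$ or $\rho|_{G_v}$ satisfies (a) or (b) of Lemma \ref{local}. Then each $f_v=f\circ\rho|_{G_v}$ is a homomorphism, and
\[
\langle\alpha;\xi,m\rangle=\sum_v\inv_v\beta(f_v).
\]
In particular $\langle\alpha;\xi,m\rangle=0$ if $f:G\to k$ is a homomorphism.
\end{prop}

\begin{proof}
By Lemma \ref{test}(4), $\xi$ is a pointwise trivial cocycle on $G$, so $f$ is defined. The image of $\xi$ in $\fn^*$ is zero. By Lemma \ref{test}(1) and (2), the left side is $\sum_v\inv_v(\alpha_\fn\cup m_v)$, and Lemma \ref{local} computes the terms. The last assertion is the reciprocity law.
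\end{proof}

\section{Unitriangular representations in all dimensions}\label{all}

We use the Lazard correspondence \cite{La}. The Campbell--Hausdorff formula turns a finite Lie ring $\fe$ of $p$-power order and class $<p$ into a group $\exp\fe$. This is an equivalence with the category of finite $p$-groups of class $<p$, and it matches subrings with subgroups. We write $\log:\exp\fe\to\fe$ for the underlying bijection.

\subsection{Lifting Lie algebras}
The next lemma is a standard spreading-out argument. It is the source of the bound $p_0(n)$.

\begin{lem}\label{spread}
Let $\mathcal X\to\mathcal Y$ be a morphism of schemes of finite type over $\Z$. If $p$ is large enough, then for every finite field $k$ of characteristic $p$, each $y\in\mathcal Y(k)$ has a lift $\tilde y\in\mathcal Y(W)$ such that every point of $\mathcal X(k)$ over $y$ lifts to a point of $\mathcal X(W)$ over $\tilde y$.
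\end{lem}

\begin{proof}
By noetherian induction we may assume that $\mathcal Y$ is integral, and we may shrink it to a non-empty open subset. If its function field has positive characteristic, there is nothing to prove for large $p$. Otherwise the generic fibre of $\mathcal X$ is covered by finitely many smooth locally closed subschemes. After shrinking, $\mathcal Y$ is smooth over $\Z$, and $\mathcal X$ is covered by subschemes which are smooth over $\mathcal Y$. Then $y$ lifts, and any lift will do.
\end{proof}

\begin{prop}\label{goodlift}
There is $p_0(n)\ge n$ such that the following holds for $p>p_0(n)$. Let $\fe$ be a Lie algebra over $k$ of dimension at most $n^2$ and nilpotent of class at most $n$, and let $\phi:\fe\to\fu$ be a homomorphism. Then $(\fe,\phi)$ lifts to a pair $(\tilde\fe,\tilde\phi)$ over $W$, with $\tilde\fe$ free as a $W$-module and of class at most $n$, having this property. Let $r:\Gamma\to\exp\fe$ be a homomorphism, $\hat\alpha\in H^2(\Gamma,\fe)$ the obstruction to lifting it to $\exp\tilde\fe$, and $\lambda\in\fe^*$ a $\Gamma$-invariant form. Then $\lambda\circ\log\circ r$ is a homomorphism, and
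\[
\hat\alpha\cup\lambda=\beta(\lambda\circ\log\circ r).
\]
\end{prop}

\begin{proof}
Let $\mathcal Y$ be the disjoint union over $d\le n^2$ of the schemes whose points in a ring $A$ consist of a Lie bracket of class $\le n$ on $A^d$ and a homomorphism from this Lie algebra to the strictly upper triangular $n\times n$ matrices over $A$. Let $\mathcal X$ classify in addition an integer $d'\le d$, a basis of $A^d$ whose first $d'$ vectors span a subalgebra, and a linear form on this subalgebra which kills its brackets. Both schemes are of finite type over $\Z$ and depend only on $n$. Take $p_0(n)$ and $(\tilde\fe,\tilde\phi)$ from Lemma \ref{spread}.

Given $\lambda$, consider the subalgebra $\fd=\{x\in\fe:\lambda([x,\fe])=0\}$. The stabilizer of $\lambda$ is $\exp\fd$, so it contains $r(\Gamma)$. By construction $(\fd,\lambda|_\fd)$ lifts to a pair $(\tilde\fd,\tilde\lambda)$, where $\tilde\fd$ is a subalgebra and a direct summand of $\tilde\fe$, and $\tilde\lambda$ kills $[\tilde\fd,\tilde\fd]$. Thus $\tilde\lambda\circ\log:\exp\tilde\fd\to W$ is a homomorphism. Compute $\hat\alpha$ using a set-theoretic lift of $r$ with values in $\exp\tilde\fd$, and apply this homomorphism.
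\end{proof}

\subsection{Proof of Theorem \ref{A}}
By \S2.1 we may assume that $\mu_{p^2}\subset L$, and it suffices to show that $\alpha_\fu=0$ for $\rho:G_L\to U_n(k)$. By \eqref{kummer}, $\beta$ vanishes for $L$ and its completions.

If $L$ is local, apply Proposition \ref{goodlift} to $\fe=\fu$ and the identity map. It shows that $\alpha_\fu$ is orthogonal to $H^0(L,\fu^*)$, so $\alpha_\fu=0$ by local duality.

Let $L$ be global and let $(\xi,m)$ be a test pair for $\fu$. We must show that $\langle\alpha_\fu;\xi,m\rangle=0$. Let $G=\rho(G_L)$. Then $\fg=\log G$ is a Lie algebra over $\F_p$. Let $\fh\subset\fu$ be its $k$-span. We keep the names $\xi$ and $m_v$ for their images in $\fh^*$.

\smallskip
\emph{Step 1: $\xi$ defines a central extension of $\fh$.} By Lemma \ref{test}(4), $\xi$ factors through $G$, so its graph is a subgroup of $\fh^*\rtimes G$. This group corresponds to the Lie ring $\fh^*\rtimes\fg$, which has class less than $n$. The graph of $\xi$ therefore corresponds to the graph of an additive Lie cocycle $\eta:\fg\to\fh^*$, where
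\[
\xi(\exp x)=\frac{e^x-1}{x}\cdot\eta(x).
\]
Here $x$ acts by $(x\cdot\mu)(x')=-\mu([x,x'])$. As the operator $(e^x-1)/x$ is invertible,
\begin{equation}\label{dictionary}
\xi(\exp x)=(\exp x)\mu-\mu\quad\Longleftrightarrow\quad\eta(x)=x\cdot\mu .
\end{equation}

By Lemma \ref{test}(4) such a $\mu$ exists for each $x\in\fg$. Hence $\eta(x)(x)=0$, and so $\eta(x)(x')=-\eta(x')(x)$ for $x,x'\in\fg$. If $\sum c_ix_i=0$ with $c_i\in k$ and $x_i\in\fg$, it follows that $\sum c_i\eta(x_i)$ vanishes on $\fg$, and hence is zero. Thus $B(x,x')=\eta(x)(x')$ extends to an alternating $k$-bilinear form on $\fh$. The cocycle relation for $\eta$ reads
\[
B([x,x'],x'')+B([x',x''],x)+B([x'',x],x')=0.
\]
So $\fe=\fh\oplus k$ is a Lie algebra of class at most $n$ for the bracket
\[
[(x,s),(x',s')]=([x,x'],B(x,x')).
\]

Let $\phi:\fe\to\fh\subset\fu$ and $z:\fe\to k$ be the projections. The adjoint action of $\exp\fe$ factors through $\exp\fh$, so $G_L$ acts on $\fe$ and $\phi$ is equivariant. In $\fe^*$ we have $\eta(x)=-x\cdot z$. Since \eqref{dictionary} holds equally for $\mu\in\fe^*$, we get $\phi^*\xi=-dz$. Consequently
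\[
\lambda_v=\phi^*m_v+z\in\fe^*
\]
is $G_v$-invariant.

\smallskip
\emph{Step 2: $\rho$ lifts to $\exp\fe$.} The preimage of $\rho(G_v)$ in $\exp\fe$ fixes $\lambda_v$. So $\lambda_v\circ\log$ is a homomorphism on this preimage, and it is the identity on the central subgroup $k$. Hence the extension $\exp\fe\to\exp\fh$ splits over $\rho(G_v)$. The obstruction in $H^2(L,k)$ to lifting $\rho$ to $\exp\fe$ is therefore everywhere locally trivial, and it vanishes by the Hasse principle for the Brauer group. Let $r:G_L\to\exp\fe$ be a lift.

\smallskip
\emph{Step 3.} Choose $(\tilde\fe,\tilde\phi)$ as in Proposition \ref{goodlift}, and let $\hat\alpha\in H^2(L,\fe)$ be the obstruction to lifting $r$ to $\exp\tilde\fe$. Since $\tilde\phi$ induces a homomorphism $\exp\tilde\fe\to U_n(W)$, we have $\phi_*\hat\alpha=\alpha_\fu$. By Lemma \ref{test}(1) and (2), and Proposition \ref{goodlift} for $\Gamma=G_v$,
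\[
\langle\alpha_\fu;\xi,m\rangle=\sum_v\inv_v(\hat\alpha\cup\lambda_v)=\sum_v\inv_v\beta(\lambda_v\circ\log\circ r|_{G_v})=0.
\]
By Lemma \ref{test}(3), $\alpha_\fu=0$. \qed

\begin{rem}\label{three}
For $n=3$ the theorem holds for every odd $p$. In the local case use Lemma \ref{local}(a) in place of Proposition \ref{goodlift}. In the global case, suppose first that $\fh$ is abelian. It then lies in the span of $E_{13}$ and one non-zero matrix $aE_{12}+bE_{23}$. This span lifts to an abelian subalgebra over $W$, and $\log\rho$ lifts because $\beta=0$.

Otherwise $\fh=\fu$, and $\fg$ contains a non-zero multiple of $E_{13}$. The construction of $B$ involves only Lie rings of class two, and \eqref{dictionary} gives $B(E_{13},\cdot)=0$. So $B(x,x')=-\mu([x,x'])$ for some $\mu\in\fu^*$, whence $\xi=d\mu$. Lemmas \ref{test}(2) and \ref{local}(a) now give $\langle\alpha_\fu;\xi,m\rangle=0$.
\end{rem}

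\section{Four dimensional representations}\label{four}

We prove Theorem \ref{B}. Adding trivial summands, we may assume that $n=4$. By \S2.1 we may also assume that $\mu_p\subset L$ and that $G=\rho(G_L)$ lies in $U_4(k)$. It suffices to show that $\langle\alpha;\xi,m\rangle=0$ for each test pair $(\xi,m)$ for $\gl$. We regard $\xi$ as a pointwise trivial cocycle on $G$.

We use two simple facts. First, a group of odd order is not the union of three proper subgroups. So if a product of at most three homomorphisms $G\to k$ vanishes identically, one of them is zero. Second, if $z\in G$ is central and $\xi(z)=0$, then all values of $\xi$ commute with $z$.

Consider the homomorphisms $\ell_i(\gamma)=\gamma_{i,i+1}$. Call $\gamma$ \emph{regular} if it has a single Jordan block, that is, if $\ell_1(\gamma)\ell_2(\gamma)\ell_3(\gamma)\ne0$.

\subsection{Groups with no regular element}
This case includes the representations that came from dimension at most three, and we impose no restriction on $k$. Some $\ell_i$ is zero. Passing to the dual representation if necessary, we may assume that $\ell_2=0$ or $\ell_1=0$.

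If $G$ acts trivially on a subspace of $k^4$ and on the quotient, then $\rho$ lifts by Kummer theory, the lift acting on the subspace by the cyclotomic character. We exclude this case.

\smallskip
\emph{Case $\ell_2=0$.} Let $\fp$ have blocks of sizes $1,2,1$, so that $G\subset1+\fn$. We have $(\gamma-1)(\gamma'-1)=c(\gamma,\gamma')E_{14}$, where $c$ is biadditive and non-zero. If $G$ is not abelian, let $z$ be a non-trivial commutator. If $G$ is abelian, then $c$ is symmetric, and we choose $z$ with $c(z,z)\neq0$. In both cases $z$ is central and $E_{14}$ is a polynomial in $z$.

Normalize $\xi(z)=0$. The values of $\xi$ then commute with $E_{14}$, so they lie in $\fp$ and satisfy $\xi_{11}=\xi_{44}$. Put $h_0=\diag(1,0,0,-1)$, so that $\tr(h_0\xi)=0$. An element $Z\in\fn$ either lies in $kE_{14}$, or is conjugate under $1+\fn$ to an element with $(1,4)$ entry zero. Accordingly $[h,Z]=Z$ for $h=h_0/2$, or for some $h\in h_0+\fn$. Lemma \ref{euler} gives $f=0$, and Proposition \ref{formula} applies.

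\smallskip
\emph{Case $\ell_1=0$.} Here $\ell_3\ne0$, by the exclusion above. If the vectors $(\gamma_{13},\gamma_{23})$ lie on a line, a change of the first two basis vectors brings us to the previous case. So assume that they span $k^2$. Then $G$ is not abelian, and after such a change of basis it contains the central element $z=1+E_{14}$. We have $\ell_2\ne0$.

Normalize $\xi(z)=0$. Then $\xi_{11}=\xi_{44}$, and the only possible entry of $\xi$ below the diagonal is $\xi_{32}$, which is a homomorphism. From $\tr\gamma_\ep=4$ and $\tr\xi=0$ we get $\xi_{32}\ell_2=0$. So $\xi$ takes values in $\fb$, and its diagonal entries are homomorphisms. The $(2,4)$ entry of the equation $(\gamma_\ep-1)^3=0$ gives
\[
0=\ell_2\ell_3(\xi_{22}+\xi_{33}+\xi_{44})=-\ell_2\ell_3\xi_{11}.
\]
Hence $\xi_{11}=\xi_{44}=0$.

Let $Z=\log\gamma$. If $Z_{34}=0$, then $h=\diag(1,1,0,0)$ satisfies $[h,Z]=Z$. If $Z_{34}\ne0$, we can clear $Z_{14}$ and $Z_{24}$ by conjugation in $U_4(k)$, so some $h\in\diag(1,1,0,-1)+\fu$ does. In both cases Lemma \ref{euler} gives $f(\gamma)=\xi_{22}(\gamma)$. So $f$ is a homomorphism, and Proposition \ref{formula} applies.

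\subsection{Groups with a regular element}

\begin{lem}\label{unip}
If $\xi$ takes values in $\fu$, then $\langle\alpha;\xi,m\rangle=0$.
\end{lem}

\begin{proof}
Let $Z\in\fu$. Up to conjugation in $U_4(k)$, the non-zero entries of $Z$ lie in one of the following sets of positions:
\[
\{12,23,34\},\quad\{23,14\},\quad\{12,24,34\},\quad\{12,13,34\},\quad\{13,14,24\}.
\]
Indeed, a non-zero $Z_{23}$ clears $Z_{13}$ and $Z_{24}$, and a non-zero $Z_{12}$ or $Z_{34}$ clears $Z_{14}$. If $Z_{23}=0$, a non-zero $Z_{12}$ also clears $Z_{13}$, and symmetrically for $Z_{34}$ and $Z_{24}$. Each of the sets is a forest on the vertices $1,2,3,4$, so the equations $h_i-h_j=1$ along its edges are solvable. Thus $[h,Z]=Z$ for some $h\in\fb$. By Lemma \ref{euler}, $f=0$, and we apply Proposition \ref{formula}.
\end{proof}

Let $g\in G$ be regular and normalize $\xi(g)=0$. After an upper triangular change of basis, $g=1+N$ with $N=E_{12}+E_{23}+E_{34}$.

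\begin{lem}\label{regular}
The cocycle $\xi$ takes values in $\fb$. If $p\ge5$, it takes values in $\fu$. If $p=3$, its diagonal is $(0,u,-u,0)$ for a homomorphism $u:G\to k$, and $u(\gamma)\neq0$ implies that $\ell_1(\gamma)=\ell_3(\gamma)\ne\ell_2(\gamma)$ and $\xi([\gamma,g])\neq0$.
\end{lem}

\begin{proof}
If $z\in G\cap(1+kE_{14})$, then $\xi(z)$ commutes with $g$, so it is a polynomial in $N$. By pointwise triviality it is supported in the first row and last column. Hence
\begin{equation}\label{centre}
\xi(z)\in kN^2+kN^3 .
\end{equation}

Give $E_{ij}$ the degree $j-i$. For $\gamma'=[g,\gamma]=g\gamma g^{-1}\gamma^{-1}$ we have $\xi(\gamma')=(\Ad g-\Ad\gamma')\xi(\gamma)$, and $\gamma'-1$ has degree $\ge2$. Suppose that the lowest non-zero homogeneous component $A$ of $\xi(\gamma)$ has negative degree. Applying this formula twice, and then \eqref{centre} to $[g,[g,\gamma]]$, we get $[N,[N,A]]=0$. So $[N,A]$ is a polynomial in $N$ of degree $\le0$ and of trace zero, and hence is zero. Then $A$ is a polynomial in $N$, which is absurd. Thus $\xi$ takes values in $\fb$.

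Now give $\ep$ the degree $1$, and fix $\gamma\in G$. The component of $\gamma_\ep-1$ of degree one is $\ell_2(\gamma)N+Y$, where
\[
Y=aE_{12}-bE_{34}+\ep H,\qquad a=(\ell_1-\ell_2)(\gamma),\quad b=(\ell_2-\ell_3)(\gamma),
\]
and $H=\diag(H_1,\dots,H_4)$ is the diagonal of $\xi(\gamma)$. Put $d_i=H_i-H_{i+1}$. The component of $[\gamma,g]_\ep-1$ of degree two is
\[
C=[Y,N]=aE_{13}+bE_{24}+\ep(d_1E_{12}+d_2E_{23}+d_3E_{34}).
\]
Since $([\gamma,g]-1)^2=0$, pointwise triviality gives $C^2=0$. Commutators of length four are trivial in $G$, so all Lie brackets of length four in $N$ and $Y$ vanish.

The relation $[N,[N,C]]=0$ says that $(d_1,d_2,d_3)=(d-\delta,d,d+\delta)$ for some $d,\delta\in k$. Then
\begin{align*}
[N,C]&=(b-a)E_{14}+\ep\delta(E_{13}+E_{24}),\\
[Y,C]&=2abE_{14}+\ep a(3d-\delta)E_{13}+\ep b(3d+\delta)E_{24}.
\end{align*}
The vanishing of $C^2$, $[Y,[N,C]]$ and $[Y,[Y,C]]$ now reads
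\[
d(a+b)+\delta(a-b)=0,\qquad 3d(b-a)+\delta(a+b)=0,\qquad 12abd=0 .
\]

If $a=b=0$, then $[\gamma,g]\in1+kE_{14}$, and \eqref{centre} gives $d=\delta=0$. Suppose that $(a,b)\ne(0,0)$. Let $p\ge5$. If $ab=0$, the first two equations have determinant $4(a^2+b^2)\ne0$. If $ab\neq0$, the third gives $d=0$ and the first two give $\delta=0$. So for $p\ge5$ the matrix $H$ is always scalar, and it is zero since its trace is zero.

Let $p=3$. If $a+b\ne0$ we get $\delta=d=0$, and if $a=-b\ne0$ we get $\delta=0$. So $\delta=0$ in all cases, and $\tr H=0$ gives $H=\diag(0,-d,d,0)$. If $d\ne0$, then $a=-b\ne0$ and $C$ has a non-zero $\ep$-part.
\end{proof}

Lemmas \ref{unip} and \ref{regular} prove Theorem \ref{B} for $p\ge5$.

\subsection{The field with three elements}
It remains to treat the case where $k=\F_3$ and $G$ has a regular element. By Lemma \ref{unip} we may assume that $u\neq0$ for every choice of $g$ and of the normalization $\xi(g)=0$. Lemma \ref{regular} then gives $\ell_1=\ell_3$ and $u=c(\ell_1-\ell_2)$ with $c=\pm1$.

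We compute $f(\gamma)$ by Lemma \ref{euler}, using a matrix $h\in\fb$ as in the proof of Lemma \ref{unip}. It equals $(h_{22}-h_{33})u(\gamma)$. If $\ell_2(\gamma)\neq0$, this is $u(\gamma)$. If $\ell_2(\gamma)=\ell_1(\gamma)=0$, it is zero. If $\ell_2(\gamma)=0\ne\ell_1(\gamma)$, then $\log\gamma$ is conjugate in $U_4(k)$ to a matrix $\ell_1(\gamma)(E_{12}+E_{34})+sE_{24}$. Using $\diag(2,1,1,0)$ we find $f(\gamma)=0$. If $s$ were zero we could also use $\diag(3,2,1,0)$, and find $f(\gamma)=u(\gamma)\ne0$. So $s\neq0$, that is, $(\gamma-1)^2\ne0$. We have shown:
\begin{enumerate}
\item[(i)] $f=-c\ell_2$ on all non-regular elements of $G$;
\item[(ii)] if $\ell_2(\gamma)=0\ne\ell_1(\gamma)$, then $\gamma_{13}+\gamma_{24}\ne0$.
\end{enumerate}

We claim that the subgroup $G_0=\{\gamma:\xi(\gamma)=0\}$ is $\langle g\rangle$, which has order $9$. Choose $g'\in G$ with $u(g')\ne0$. Multiplying it by a power of $g$, we may assume that $\ell_2(g')=0$. Let $\gamma\in G_0$. As $u(\gamma)=0$, after multiplying by a power of $g$ we have $\ell_i(\gamma)=0$ for all $i$. Applying (ii) to $g'$, $g'\gamma$ and $g'\gamma^2$ gives $\gamma_{13}+\gamma_{24}=0$.

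The commutator $[g',g]$ has order $3$, and its $(1,3)$ and $(2,4)$ entries are opposite and non-zero. Also $g^3=1+E_{14}$. So $\gamma\in[g',g]^i\langle g^3\rangle$ for some $i\in\F_3$. By Lemma \ref{regular}, $[g',g]\notin G_0$. Hence $i=0$, proving the claim.

Suppose that $\rho(G_v)$ contains a regular element. The claim, applied to this element and to the normalization $\xi-dm_v$, shows that $\rho(G_v)$ is cyclic of order $9$. Then $\beta$ kills both $f_v$ and $\ell_2\circ\rho|_{G_v}$. For all other $v$, (i) gives $f_v=-c\ell_2\circ\rho|_{G_v}$. By Proposition \ref{formula} and reciprocity,
\[
\langle\alpha;\xi,m\rangle=-c\sum_v\inv_v\beta(\ell_2\circ\rho)=0.
\]
This completes the proof of Theorem \ref{B}. \qed

\section{Non-liftable representations of bounded dimension}\label{examples}

We prove Theorem \ref{C}. Let $p\ge5$ and $k=\F_p$. Since we can add trivial summands, it suffices to treat $n=\min(p,8)$. We first construct a pointwise trivial cocycle whose function $f$ is not additive, and then realize it over $L$.

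\subsection{The finite group}
Put
\[
(a,b,j)=\begin{cases}(p-2,\,2,\,1)&\text{if }p\le7,\\ (4,\,4,\,2)&\text{if }p\ge11.\end{cases}
\]
Thus $n=a+b$ and $b=2j$. Let $V$ have the ordered basis
\[
u_{a-1},\dots,u_0,\ w_{b-1},\dots,w_0,
\]
and put $u_a=w_b=0$. Grade $V$ by $\deg u_i=i$ and $\deg w_i=i-1$. Define $Y\in\fu$, of degree $1$, by
\[
Yu_i=u_{i+1},\qquad Yw_i=w_{i+1}\ \ (i\ne j),\qquad Yw_j=w_{j+1}+u_j .
\]
We have $Y^{p-1}=0$. Let $X\in\fu$, of degree $0$, send $w_j$ to $u_{j-1}$ and kill the other basis vectors. Define $H\in\fb$ as follows. If $p\le7$, then $H=1+X$. If $p\ge11$, then $Hu_0=u_0$, $Hw_3=-w_3$, and $H$ kills the other basis vectors.

Let $M$ be the space of endomorphisms of $V$ which have image in $\langle u_i:i\ge j-1\rangle$, and which kill all the $u_i$ and all the $w_i$ with $i>j$. For $x\in M$ let $t(x)$ be the coefficient of $u_{j-1}$ in $xw_j$. The following properties are immediate.
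\begin{itemize}
\item $X\in M$, $t(X)=1$, $M^2=0$, and $YM+MY\subset\ker t\subset M$.
\item $Y^iMY^{i'}=0$ if $i+i'\ge p-1$.
\item $Hx=xH=\kappa x$ for $x\in M$, where $\kappa=1$ if $p\le7$ and $\kappa=0$ if $p\ge11$.
\end{itemize}

\begin{lem}\label{pencil}
Let $x\in M[\ep]$ have reduction $\bar x\in M$. Assume that $x=0$ or $t(\bar x)\ne0$. Put $T=Y+\ep H+x$ and $Z=Y+\bar x$.
\begin{enumerate}
\item There is $m\in\gl$ with $T=(1-\ep m)Z(1+\ep m)$.
\item There is $h\in\fb$ with $[h,Z]=Z$, whose diagonal entry at $u_i$ is $i$, and whose diagonal entry at $w_i$ is $i-1$ if $x=0$ and $i-2$ if $t(\bar x)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
As $T$ is nilpotent, $V[\ep]$ is a module over the power series ring $\Lambda=\F_p[\ep][[T]]$. It is generated by $u_0$ and $w_0$.

If $p\le7$, then $T-\ep=Y+\ep X+x$, and for some $e\in\Lambda$ we have
\[
(T-\ep)^{p-2}u_0=0,\qquad (T-\ep)^2w_0=eu_0.
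\]
If $p\ge11$, then $u_1=(T-\ep)u_0$, $(T+\ep)w_3=0$, and $T^3w_0=w_3+eu_1$ for some $e\in\Lambda$. Therefore
\[
T^3(T-\ep)u_0=0,\qquad T^3(T+\ep)w_0=eT^2u_0.
\]
In both cases we can take $e=T$ if $x=0$. In general $e\equiv t(\bar x)$ modulo $(\ep,T)$, so $e$ is a unit if $t(\bar x)\neq0$.

The two displayed relations define a module which is free of rank $n$ over $\F_p[\ep]$, so they present $V[\ep]$. The matrix of relations has determinant $T^n$. Its entry $eT^{2j-2}$ is a unit times a power $T^d$, and it divides the other entries. By row and column operations,
\[
V[\ep]\cong\Lambda/(T^d)\oplus\Lambda/(T^{n-d}).
\]
So $T$ is conjugate over $\F_p[\ep]$ to a matrix with entries in $\F_p$, which gives (1).

If $x=0$, the degree operator satisfies (2). Otherwise let $\bar e\in\F_p[[T]]^\times$ be the reduction of $e$. The vectors $u_i'=Z^i\bar e(Z)u_0$ for $i<a$ and $w_i'=Z^iw_0$ for $i<b$ form a basis which defines the same flag as the original one. We have $Zw'_{b-1}=u'_{2j-2}=u'_{b-2}$. So we can take $hu_i'=iu_i'$ and $hw'_i=(i-2)w_i'$.
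\end{proof}

Let $g=\exp Y$, and let $\fa\subset M$ be the span of the elements $(\ad Y)^iX$ for $i\ge0$. It is a graded subspace. On $M$ we have $\Ad g=\exp(\ad Y)$. So $\fa$ is stable under $\Ad g$, and
\begin{equation}\label{coinv}
(\Ad g-1)\fa=\fa\cap\ker t,\qquad(\Ad g-1)^{p-1}\fa=0 .
\end{equation}
Put $G=(1+\fa)\rtimes\langle g\rangle\subset U_n(\F_p)$. This group has exponent $p$, because $n\le p$.

\begin{prop}\label{jump}
There is a pointwise trivial cocycle $\xi$ on $G$, with values in $\fb$ and vanishing on $1+\fa$, such that for $x\in\fa$
\[
f((1+x)g)=\begin{cases}f_0&\text{if }t(x)=0,\\ f_1&\text{if }t(x)\ne0,\end{cases}
\]
where $f_0$ and $f_1$ are distinct elements of $\F_p$.
\end{prop}

\begin{proof}
Put $g_\ep=\exp(Y+\ep H)$. By Lemma \ref{pencil} it is conjugate to $g$, so it has order $p$. For $x\in M$ we have $g_\ep x=(1+\kappa\ep)gx$ and $xg_\ep=(1+\kappa\ep)xg$. So $g_\ep$ and $g$ act in the same way on $M$ by conjugation. Hence $(1+x)g^i\mapsto(1+x)g_\ep^i$ is a homomorphism on $G$. It defines a cocycle $\xi$ with values in $\fb$ which vanishes on $1+\fa$.

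Every other element of $G$ is a power of some $\gamma=(1+x)g$, and the diagonal of $\xi(\gamma)$ is that of $H$. If $t(x)=0$, then by \eqref{coinv} the element $\gamma$ is conjugate to $g$ under $1+\fa$, and we use the first case of Lemma \ref{pencil}. If $t(x)\ne0$, then $\log\gamma_\ep=Y+\ep H+x'$, where $x'\in M[\ep]$ and $\bar x'\equiv x$ modulo $YM+MY$. As $\gamma_\ep=\exp\log\gamma_\ep$, we can use the second case.

Part (1) of the lemma shows that $\xi$ is pointwise trivial. Part (2) and Lemma \ref{euler} show that $f(\gamma)$ depends only on whether $t(x)$ vanishes, and that $f_0-f_1$ is the sum of the diagonal entries of $H$ at the $w_i$. This sum is $2$ if $p\le7$ and $-1$ if $p\ge11$.
\end{proof}

\subsection{The Galois representation}
Let $L$ be as in Theorem \ref{C}, put $K=L(\mu_p)$, and fix a generator of $\mu_p$. By hypothesis $1+p$ is a value of the mod $p^2$ cyclotomic character of $G_L$. So there are distinct finite places $v_1,v_2$ of $L$ whose norms are congruent to $1+p$ modulo $p^2$.

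Choose $\pi\in L^\times$ of valuation $1$ at both places. Let $y:G_L\to\mu_p\cong\F_p$ be a Kummer cocycle for $\pi$, and put $F=K(\pi^{1/p})$. At $v_1$ and $v_2$ the character $\omega$ is unramified with value $1$ on Frobenius. Hence
\begin{equation}\label{equal}
\inv_{v_1}(\omega\cup y)=\inv_{v_2}(\omega\cup y)\ne0 .
\end{equation}
Both places have decomposition group $\gal(F/K)$ in $\gal(F/L)$, and $y$ identifies this group with $\F_p$.

For $c\in\F_p^\times$ let $\lambda(c)$ act by $c^i$ on the part of $V$ of degree $i$. Since $Y$ has degree one, $r(\sigma)=g^{y(\sigma)}\lambda(\chi(\sigma))$ is a representation of $\gal(F/L)$. Conjugation by $r$ makes $\fa$ a Galois module, and $t:\fa\to\F_p$ is invariant. By \eqref{coinv} the norm of $\langle g\rangle$ kills $\fa$. So there is a class $\eta_0\in H^1(\gal(F/K),\fa)$ whose cocycle sends $1\in\F_p$ to $X$.

Let $S$ consist of the places of $L$ which are archimedean, divide $p$, or ramify in $F$.

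\begin{lem}\label{realize}
There is a class $\eta\in H^1(L,\fa)$ which restricts to the inflation of $\eta_0$ at $v_1$, to the inflation of $-\eta_0$ at $v_2$, and to zero at the other places of $S$, and which ramifies outside $S$ only at places that split completely in $F$.
\end{lem}

\begin{proof}
Put $\fa'=\Hom(\fa,\mu_p)$. The group of classes in $H^1(L,\fa')$ unramified outside $S$ is finite. By the Chebotarev density theorem there is a finite set $Q$ of places outside $S$, split completely in $F$, such that every class in this group which vanishes at all places of $Q$ is inflated from $\gal(F/L)$.

By Poitou--Tate duality \cite[I, Theorem 4.10]{Mi}, the classes in $H^1(L,\fa)$ and in $H^1(L,\fa')$ unramified outside $S\cup Q$ have images in the sums of the local cohomology groups over $S\cup Q$ which are exact annihilators of each other. As we impose no condition at $Q$, it suffices to show that
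\[
\inv_{v_1}(\eta_0\cup\theta)-\inv_{v_2}(\eta_0\cup\theta)=0
\]
for every $\theta\in H^1(\gal(F/L),\fa')$. The class $\eta_0\cup\theta$ lies in the one-dimensional space $H^2(\gal(F/K),\mu_p)$, which is spanned by $\beta(y)$. So the equality follows from \eqref{kummer} and \eqref{equal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Represent $\eta$ by a cocycle, and define
\[
\rho:G_L\to\GL(V),\qquad\rho(\sigma)=(1+\eta(\sigma))\,r(\sigma).
\]
We show that even $\rho|_{G_K}$, which takes values in $G$, does not lift. Let $\alpha$ be its obstruction class, and pull back to $G_K$ the cocycle $\xi$ of Proposition \ref{jump}.

Let $v$ be a finite place of $K$. If $y$ vanishes on $G_v$, then so does $\xi$, and we put $m_v=0$. Otherwise $\rho(G_v)$ is cyclic. For $v$ above $S$ this follows from the prescribed restrictions of $\eta$, and at the remaining such $v$ the representation $\rho$ is unramified. So $\rho(G_v)$ is generated by an element $\gamma_v=(1+x_v)g$, and we put $m_v=m_{\gamma_v}$.

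This gives a test pair to which Proposition \ref{formula} applies. We have $f_v=0$ in the first case, and $f_v=f(\gamma_v)\,y|_{G_v}$ in the second. Moreover $t(x_v)\ne0$ exactly when the character $t\circ\eta$ of $G_L$ is non-trivial on $G_v$. Among the places above $S$, this happens precisely for those above $v_1$ and $v_2$. At the places not above $S$ the character $y$ is unramified, so $\beta(y)$ is locally trivial. Therefore
\[
\langle\alpha;\xi,m\rangle=f_0\sum_v\inv_v\beta(y)+(f_1-f_0)\sum_{v\mid v_1v_2}\inv_v\beta(y).
\]

The first sum is zero by reciprocity. By \eqref{kummer}, $\beta(y)$ is the restriction to $K$ of the class $-\omega\cup y\in H^2(L,\mu_p)$. The places $v_1$ and $v_2$ split completely in $K$, so \eqref{equal} gives
\[
\langle\alpha;\xi,m\rangle=2\,[K:L]\,(f_0-f_1)\inv_{v_1}(\omega\cup y)\ne0 .
\]
Hence $\alpha\ne0$.
\end{proof}

\begin{rem}\label{open}
Suppose that $p\ge5$ and $\mu_{p^2}\not\subset L(\mu_p)$. By Theorems \ref{B} and \ref{C}, the least dimension of a representation of $G_L$ which does not lift lies between $5$ and $\min(p,8)$. It equals $5$ for $p=5$, and we have not determined it for larger $p$. For $p=3$ and $k=\F_3$ it lies between $5$ and $12$, by Theorem \ref{B} and \cite[Theorem 1.3]{Sc}. We have not settled dimension four over proper extensions of $\F_3$. Finally, we have given no explicit value of $p_0(n)$ for $n\ge4$, and Theorem \ref{A} says nothing about the primes below this bound.
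\end{rem}

\end{document}
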